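\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Mas}{\operatorname{Mas}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The $\SL(2,\R)$ Casson--Lin invariant of alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}

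\begin{document}

\begin{abstract}
We count irreducible $\SL(2,\R)$ representations of a link group which send the meridians to rotations through prescribed angles. For every non-split alternating link, we show that the count is well defined and equals half the difference of two values of the multivariable signature. For two-bridge knots, we refine the count by the Euler number and prove the Enhanced Riley Conjecture of Dunfield and Rasmussen. We deduce left-orderability for a half-line of surgeries on every special alternating knot, for the expected range of surgeries on two-bridge knots, and for many branched covers of alternating links.
\end{abstract}

\maketitle

\section{Introduction}

Lin \cite{Lin} discovered that the signature of a knot counts trace-free $\SU(2)$ representations of its group. Herald \cite{Herald} and Heusener and Kroll \cite{HK} showed that other meridional traces give the other Levine--Tristram signatures. B\'enard and Conway \cite{BC} defined a multivariable count $h_L$ for links, and they and Liu and Saveliev \cite{LS} identified it with a symmetrized Cimasoni--Florens signature \cite{CF} when $L$ has two components with non-zero linking number. The main use of such formulas is that they produce representations out of abelian data.

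One would like to do the same for $\SL(2,\R)$, because its representations yield the left orders predicted by the L-space conjecture \cite{BGW,CD}. The difficulty is that $\SL(2,\R)$ is not compact. Dunfield and Rasmussen \cite{DR} developed the theory for small knots, whose exteriors contain no closed essential surfaces, and more generally under the assumption that the relevant space of real characters is compact. They computed the count for small alternating knots and for small Montesinos knots.

In this paper we construct and compute the $\SL(2,\R)$ count for all non-split alternating links, with no hypothesis on essential surfaces, linking numbers, or the number of components. Denote by $C_\alpha$ the conjugacy class in $\SL(2,\R)$ of the counterclockwise rotation of $\R^2$ through the angle $\alpha$.

\begin{theorem}\label{T:main}
Let $L = L_1\cup\ldots\cup L_\mu \subset S^3$ be a non-split alternating oriented link. Let $\alpha\in(0,\pi)^\mu$, put $\omega_j = e^{2i\alpha_j}$, and suppose that the multivariable Alexander polynomial satisfies $\Delta_L(\omega)\neq 0$. Then the conjugacy classes of irreducible representations $\pi_1(S^3\setminus L)\to \SL(2,\R)$ sending the meridians of each $L_j$ to $C_{\alpha_j}$ form a compact space, and their signed count is
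\begin{equation}\label{E:main}
h^{\R}_L(\alpha)\;=\;\frac12\,\big(\sigma_L(\omega_1,\ldots,\omega_\mu)-\sigma_L(-1,\ldots,-1)\big).
\end{equation}
\end{theorem}

No symmetrization appears in \eqref{E:main}. A rotation is not conjugate to its inverse in $\SL(2,\R)$, so this count, unlike $h_L$, remembers the orientations of the components.

The proof has two steps. In Section \ref{S:compact}, we use a maximum principle on an alternating diagram to bound the distances between the centers of the meridional rotations in the hyperbolic plane. The bound gives compactness, and it also shows that there is nothing to count at $\alpha=(\pi/2,\ldots,\pi/2)$. In Section \ref{S:wall}, we show that the change in the count as $\alpha$ varies is a Maslov index, and we identify that index with half the change in $\sigma_L$.

As $\alpha\to 0$, rotations degenerate to parabolic elements. Riley \cite{Riley1} conjectured, and Gordon \cite{Gordon} proved, that a two-bridge knot $K$ has at least $|\sigma(K)|/2$ irreducible $\SL(2,\R)$ characters with meridional trace $2$. Each such character has an Euler number $e\in\Z$, defined up to sign. Dunfield and Rasmussen count the characters with the weights $t^e+t^{-e}$ and with their Casson--Lin multiplicities, and obtain the extended Lin invariant $\widetilde h(K)\in\Z[t^{\pm1}]$. Our second result is their Enhanced Riley Conjecture.

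\begin{theorem}\label{T:riley}
Let $K$ be a two-bridge knot with signature $\sigma$. Then
\[
\widetilde h(K)\;=\;-\,\frac{t^{\sigma}-t^{-\sigma}}{t-t^{-1}}.
\]
In particular, every odd integer of absolute value less than $|\sigma|$ is the Euler number of a parabolic $\SL(2,\R)$ representation of the knot group.
\end{theorem}

This is proved in Section \ref{S:riley} by finding a single real function on a half-line which locates the representations and gives both their Euler numbers and their multiplicities. The two theorems have the following applications, for which Section \ref{S:order} prepares the ground. In our convention the right-handed trefoil has signature $-2$.

\begin{theorem}\label{T:order}
The following manifolds have left-orderable fundamental groups.
\begin{enumerate}
\item The surgery $S^3_r(K)$ for every rational $r<|\sigma(K)|-1$, where $K$ is a two-bridge knot with $\sigma(K)<0$.
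\item The surgery $S^3_r(K)$ for every rational $r<1$, where $K$ is a non-trivial knot with a diagram that is both alternating and positive.
\item Any finite abelian branched cover of a prime non-split alternating link $L$ whose deck group has a character taking values $\omega_j\neq1$ on the meridians, with $\sigma_L(\omega)\neq\sigma_L(-1,\ldots,-1)$.
\end{enumerate}
\end{theorem}

The range in (1) is the one anticipated in \cite{DR}, where the range $r<1$ was obtained; for double twist knots see also \cite{Gao,KTT}. Up to mirror image, (2) covers all non-trivial special alternating knots. By (3), a prime alternating knot whose signature function is non-constant away from the roots of $\Delta_K$ has left-orderable $n$-fold cyclic branched covers for all large $n$. This answers for alternating knots a question of Boileau, Boyer and Gordon \cite{BBG} which was answered for small knots in \cite{DR}. The L-space conjecture predicts further slopes in (1) and (2), and our argument does not reach them.

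We close by naming the sources of our methods. The maximum principle is a quantitative relative of the proofs in \cite{BGW,Greene} that double branched covers of alternating links are not left-orderable. Bifurcation from abelian representations is studied in \cite{Herald,HK,DR}. Our comparison of the Maslov index with the signature rests on the Gambaudo--Ghys formula \cite{GG}, as extended by Cimasoni and Conway \cite{CC}. The function used for Theorem \ref{T:riley} is a geometric counterpart of the Sturm sequence in \cite{Gordon}. The passage from representations to orders follows \cite{CD,DR,Hu}.

\section{Preliminaries}\label{S:prelim}

This section collects what we need about the signature and about $\SL(2,\R)$, and then defines $h^\R_L$.

\subsection{The Cimasoni--Florens signature}
The signature $\sigma_L$ of a $\mu$-colored link is an integer valued function on $(S^1\setminus\{1\})^\mu$. It is the signature of a Hermitian form on the first homology of a C-complex, it is locally constant off the zero set of $\Delta_L$, and for $\mu=1$ it is the Levine--Tristram signature \cite{CF}. Write $\C^\omega$ for the local system in which meridians of color $j$ act by $\omega_j$. According to \cite[Section 2.3]{BC},
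\begin{equation}\label{E:alex}
H^1(S^3\setminus L;\C^\omega)\neq0\quad\Longleftrightarrow\quad\Delta_L(\omega)=0.
\end{equation}

Fix a coloring $c=(c_1,\ldots,c_n)$ of $n\ge2$ points by $\mu$ colors, and let $B_c$ be the group of braids preserving it. Let $\Sigma$ be the double of the $n$-punctured disk, so that
\begin{equation}\label{E:sigma}
\pi_1(\Sigma)=\langle\, x_1,\ldots,x_n,y_1,\ldots,y_n\mid x_1\cdots x_n=y_1\cdots y_n\,\rangle .
\end{equation}
The space $E=H^1(\Sigma;\C^\omega)$ has dimension $2n-2$. The local system is acyclic near the punctures, hence the cup product on $E$ is non-degenerate. A braid $\beta\in B_c$ determines a Lagrangian $V_\beta\subset E$, which consists of the classes extending over the exterior of the braid. If $\omega_{c_1}\cdots\omega_{c_n}\neq1$, then $E$ splits into the cohomologies of the two disks, and $V_\beta$ is the graph of the reduced colored Gassner representation. Its Meyer cocycle is then the Maslov triple index $\tau(V_1,V_\beta,V_{\beta\gamma})$.

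\begin{theorem}[Cimasoni--Conway \cite{CC}]\label{T:CC}
Suppose that $\omega_1,\ldots,\omega_\mu$ are roots of unity whose orders are distinct primes greater than $n$. Then, for all $\beta,\gamma\in B_c$,
\[
\sigma_{\widehat\beta}(\omega)+\sigma_{\widehat\gamma}(\omega)-\sigma_{\widehat{\beta\gamma}}(\omega)\;=\;\epsilon\,\tau(V_1,V_\beta,V_{\beta\gamma}),
\]
where $\epsilon=\pm1$ depends only on the sign conventions.
\end{theorem}

\subsection{Geometry of $\SL(2,\R)$}\label{S:geom}
Identify $G=\SL(2,\R)$ with $\SU(1,1)$ so that $C_\alpha$ contains $\operatorname{diag}(e^{i\alpha},e^{-i\alpha})$. For $0<\alpha<\pi$, an element of $C_\alpha$ rotates the hyperbolic disk $\D$ through the angle $2\alpha$, and taking its center identifies $C_\alpha$ with $\D$. A tuple of such elements is reducible exactly when all the centers coincide, in which case it is abelian. If $X_1\in C_{\alpha_1}$ and $X_2\in C_{\alpha_2}$ have centers at distance $d$, then
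\begin{equation}\label{E:cos}
\tfrac12\tr(X_1X_2)=\cos\alpha_1\cos\alpha_2-\sin\alpha_1\sin\alpha_2\cosh d .
\end{equation}

Parameterize the lines in $\R^2$ by $t\in\R/\Z$, where $\pi t$ is the angle with the first axis. The universal cover $\widetilde G$ acts faithfully on $\R$, so it is left-orderable. Its center is generated by $\zeta(t)=t+1$. The translation number $\rot:\widetilde G\to\R$ is continuous and invariant under conjugation.

Every $X\in C_\alpha$ has a unique lift $\widetilde X$ with $\rot \widetilde X=\alpha/\pi$. This lift satisfies $\widetilde X(t)>t$ for all $t$, and $\rot$ maps its centralizer isomorphically onto $\R$. These lifts respect conjugation, and therefore the Wirtinger relations. Hence a representation $\rho$ of a link group with meridians in the classes $C_{\alpha_j}$ has a canonical lift $\widetilde\rho$. For a knot with Seifert longitude $\ell$, we put
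\[
e(\rho)=\rot\widetilde\rho(\ell).
\]
The function $e$ is continuous and vanishes on abelian representations.

Let $C_0$ be the class of parabolic elements of trace $2$ that move lines counterclockwise. We lift them so that they have fixed points in $\R$. The same formula then defines $e(\rho)$ for $\alpha=0$, where it is an integer, the \emph{Euler number}.

\subsection{The invariant}\label{S:def}
We follow the construction of \cite{Lin,BC}. Present $L$ as the closure of $\beta\in B_c$, and let $R^\alpha=C_{\alpha_{c_1}}\times\ldots\times C_{\alpha_{c_n}}\cong\D^n$. Braids act on the right, the $i$-th generator replacing $(X_i,X_{i+1})$ with $(X_iX_{i+1}X_i^{-1},X_i)$. The diagonal $\Lambda^\alpha$ and the graph $\Gamma^\alpha$ of $\beta$ both lie in
\[
H^\alpha=\{\,(X,Y)\in R^\alpha\times R^\alpha\mid X_1\cdots X_n=Y_1\cdots Y_n\,\}.
\]
The map $\Phi(X,Y)=X_1\cdots X_n(Y_1\cdots Y_n)^{-1}$ is a submersion at irreducible tuples, because the Killing form identifies the cokernel of its derivative with the Lie algebra of the common centralizer. The group $G/\{\pm1\}$ acts freely and properly on irreducible tuples. We obtain manifolds $\widehat\Lambda^\alpha$ and $\widehat\Gamma^\alpha$ of dimension $2n-3$ in a manifold $\widehat H^\alpha$ of dimension $4n-6$. Their intersection $\cZ^\alpha$ is the space of conjugacy classes in Theorem \ref{T:main}.

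We will form the quotients by placing the center of $X_1$ at $0\in\D$ and dividing by the remaining circle of rotations. The abelian representation becomes the origin of this slice. The complex orientation of $\D$, a fixed orientation of $G$, and the base--fiber rule orient all three quotients.

\begin{definition}
The link $L$ is \emph{proper} if, whenever $\alpha$ ranges over a compact subset of $(0,\pi)^\mu$, the corresponding representations in the slice, including the abelian ones, form a compact set.
\end{definition}

If irreducible representations in the slice converge to the origin, then rescaling their centers produces a non-zero class in $H^1(S^3\setminus L;\C^\omega)$. By \eqref{E:alex}, the space $\cZ^\alpha$ is therefore compact when $L$ is proper and $\Delta_L(\omega)\ne0$. In this case we define
\[
h_L^\R(\alpha)=\varepsilon_n\,\big\langle\widehat\Lambda^\alpha,\widehat\Gamma^\alpha\big\rangle_{\widehat H^\alpha},
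\]
using a compactly supported perturbation if the intersection is not transverse. The sign $\varepsilon_n$ depends only on $n$ and will be fixed in Section \ref{S:sign}. For alternating links, independence of the braid will follow from \eqref{E:main}.

More generally, any compact open subset of $\cZ^\alpha$ has an intersection number. If an open subset of $\bigcup_\alpha\cZ^\alpha$ is proper over an interval of parameters, then the intersection number of its fiber is constant. All of this applies to any bridge decomposition of $L$, with $\Lambda^\alpha$ and $\Gamma^\alpha$ the representation spaces of the two trivial tangles.

\section{Compactness}\label{S:compact}

\begin{proposition}\label{P:bound}
Let $L$ have a connected alternating diagram with $N\geq1$ crossings, and let $\rho$ be a representation with meridians in the classes $C_{\alpha_j}$. Then the centers of any two Wirtinger generators are at distance at most $2^N\kappa$, where
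\[
\tanh \kappa=\max_j|\cos\alpha_j|.
\]
Consequently, $L$ is proper, and $\cZ^\alpha$ is empty for $\alpha=(\pi/2,\ldots,\pi/2)$.
\end{proposition}

\begin{proof}
Let $p_a\in\D$ be the center associated with the arc $a$. Since the diagram alternates, $a$ passes over exactly one crossing. Let $a'$ and $a''$ be the arcs that end there. By the Wirtinger relation, a rotation about $p_a$ through $\pm2\alpha_j$ carries $p_{a'}$ to $p_{a''}$, where $j$ is the color of $a$. The three points form an isosceles triangle with apex $p_a$. If $m$ is the midpoint of its base, then
\[
\tanh d(p_a,m)=|\cos\alpha_j|\,\tanh d(p_a,p_{a'}),
\]
so that $d(p_a,m)\le\kappa$.

Fix an arc $b$, let $M=\max_a d(p_b,p_a)$, and put $\delta_a=M-d(p_b,p_a)\geq0$. The distance from $p_b$ is a convex $1$-Lipschitz function, hence $\delta_{a'}+\delta_{a''}\le2\delta_a+2\kappa$. In particular, each of $\delta_{a'}$ and $\delta_{a''}$ is at most $2\delta_a+2\kappa$.

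Consider the directed graph on the $N$ arcs with the edges $a\to a'$ and $a\to a''$. It is connected because the diagram is. Each vertex has two outgoing edges, and it has two incoming edges because an arc has two ends. The graph is therefore Eulerian. Follow a directed path of length less than $N$ from an arc with $\delta_a=0$ to the arc $b$. This gives $M=\delta_b\le 2\kappa\,(2^{N-1}-1)\le2^N\kappa$.

Properness follows at once. If all $\alpha_j=\pi/2$, then $\kappa=0$ and $\rho$ is abelian.
\end{proof}

The next proposition is not needed for the theorems in the introduction, but it shows that the results of Section \ref{S:wall} apply more widely. Its hypothesis holds for small knots and for Montesinos knots \cite{Oertel}.

\begin{proposition}\label{P:surface}
Let $L$ be a non-split link such that every closed incompressible surface in its exterior contains a loop freely homotopic to a meridian. Then $L$ is proper.
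\end{proposition}

\begin{proof}
Otherwise, the representations in the slice over some compact cube of parameters form an unbounded semialgebraic set. The curve selection lemma gives a representation in $\SL(2,\R((t)))$ such that the meridional traces lie in $\R[[t]]$ and have constant terms in $(-2,2)$, while some other trace has a pole by \eqref{E:cos}. The action on the Bruhat--Tits tree of $\R((t))$ is thus non-trivial.

An element fixing an edge reduces modulo $t$ to a real triangular matrix, whose trace has absolute value at least $2$. So a meridian fixes no edge. Its trace is integral, so it fixes a vertex. That vertex is unique, and hence fixed by the whole peripheral subgroup. By \cite[Proposition 2.3.1]{CS}, there is a closed incompressible surface whose group fixes an edge. This contradicts the hypothesis.
\end{proof}

\begin{remark}
Neither argument is uniform as $\alpha\to0$, so we make no claim about parabolic representations of general alternating knots. Real ideal points associated with Conway spheres are studied by Wang \cite{Wang}.
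\end{remark}

\section{Wall crossing and the multivariable signature}\label{S:wall}

The goal of this section is the following result.

\begin{theorem}\label{T:wall}
Let $L=\widehat\beta$ be a proper link. Then $h^\R_L(\alpha)-\frac12\sigma_L(\omega)$ takes the same value at all $\alpha$ with $\Delta_L(\omega)\neq0$.
\end{theorem}

\subsection{The local model}
Let $z_i$ and $z_i'$ be the centers of $X_i$ and $Y_i$, with $z_1=0$. Near the origin, write
\[
\log\Phi=\begin{pmatrix} ih&f\\ \bar f&-ih\end{pmatrix}.
\]
When all the centers are multiplied by $e^{it}$, the function $h$ is unchanged and $f$ is multiplied by $e^{it}$. Let $N^\alpha$ be the zero set of $f$ near the origin. It contains $H^\alpha$ as the zero set of $h$.

\begin{lemma}\label{L:hessian}
The set $N^\alpha$ is a smooth manifold with tangent space $E$ at the origin. The tangent spaces of $\Lambda^\alpha$ and $\Gamma^\alpha$ there are $V_1$ and $V_\beta$. The function $h$ has a critical point at the origin, with quadratic part $u\mapsto-i\int_\Sigma u\wedge\bar u$ on $E$.
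\end{lemma}

\begin{proof}
Let $[v]$ be the matrix with zero diagonal and off-diagonal entries $v,\bar v$. Up to terms of third order in $z$, the element of $C_{\alpha_j}$ with center $z$ equals
\[
\exp[z]\,\exp[-\omega_j z]\,\operatorname{diag}(e^{i\alpha_j},e^{-i\alpha_j}).
\]
After moving the diagonal factors to the right, where they cancel, $\Phi$ becomes $\exp[v_1]\cdots\exp[v_{4n}]$. Here $v_1,v_2,\ldots$ are the successive sides of the polygonal path with vertices
\[
0,\quad z_1,\quad T_1(0),\quad T_1(z_2),\quad T_1T_2(0),\quad\ldots,
\]
and $T_1,\ldots,T_{2n}$ are the Euclidean rotations with the same centers and angles as the factors of $\Phi$. By the Campbell--Baker--Hausdorff formula, again up to third order,
\[
f=\sum_j v_j\qquad\text{and}\qquad h=\sum_{j<k}\Im(v_j\bar v_k).
\]

The derivative of $f$ in $z_1'$ is $\omega_{c_1}-1\ne0$, so $N^\alpha$ is smooth. Its tangent vectors are the configurations for which the path closes up. These are the actions of $\pi_1(\Sigma)$ on $\C$ with linear part $\omega$, taken up to translation, and they form the space $E$. The same description identifies the tangent spaces of $\Lambda^\alpha$ and $\Gamma^\alpha$.

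For a closed path, the quadratic part of $h$ is $-2$ times the enclosed area. Choose an equivariant map $\varphi$ from the universal cover of $\Sigma$ to $\C$ which is locally constant near the punctures, and which sends a system of arcs from the base point to the punctures onto the sides of the polygon. Then $u=d\varphi$ is a compactly supported representative of the class in $E$. Cutting $\Sigma$ along the arcs shows that the area is $\frac i2\int_\Sigma u\wedge\bar u$.
\end{proof}

\begin{lemma}\label{L:normal}
For $\alpha$ near any given point of $(0,\pi)^\mu$, there are equivariant coordinates $(x,y)\in\C^{n-1}\times\C^{n-1}$ near the origin of $N^\alpha$, depending smoothly on $\alpha$, in which
\[
h=\Im\langle x,y\rangle,\qquad \Lambda^\alpha=\{y=0\},\qquad\Gamma^\alpha=\{y=F_\alpha(x)\}.
\]
The derivative $A_\alpha=dF_\alpha(0)$ is Hermitian, and it is invertible if and only if $\Delta_L(\omega)\neq0$.
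\end{lemma}

\begin{proof}
Begin with the coordinates $x'=(z_i)_{i\geq2}$ and $y=(z_i'-z_i)_{i\geq 2}$, in which $\Lambda^\alpha=\{y=0\}$. Since $h$ vanishes on $\Lambda^\alpha$,
\[
h(x',y)=\int_0^1\frac{d}{dt}\,h(x',ty)\,dt=\Im\langle g(x',y),y\rangle
\]
for a smooth equivariant map $g$. The quadratic part of $h$ is non-degenerate, so $\partial g/\partial x'$ is invertible at the origin. Hence $x=g+sy$ and $y$ are coordinates with $h=\Im\langle x,y\rangle$, for any real $s$.

As $V_\beta$ is Lagrangian, its intersections with the subspaces $\{dg+sy=0\}$ for distinct $s$ have mutually orthogonal $y$-components. All but finitely many of these intersections therefore vanish, and for such $s$ the manifold $\Gamma^\alpha$ is a graph over $x$. Equivariance makes $A_\alpha$ complex linear, and the identity $\Im\langle x,F_\alpha(x)\rangle=0$ makes it Hermitian. Finally, $\ker A_\alpha=V_1\cap V_\beta=H^1(S^3\setminus L;\C^\omega)$, and \eqref{E:alex} applies.
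\end{proof}

\subsection{The Maslov index}
Two paths $V$ and $V'$ of Lagrangians have a Maslov index $\Mas(V,V')\in\frac12\Z$; see \cite{RS,CLM}. It is additive under concatenation, invariant under isometries and under homotopies with fixed ends, and zero if $\dim V\cap V'$ is constant. On an interval where a third Lagrangian $W$ is transverse to both, $2\Mas(V,V')$ is the increment of $\tau(V,V',W)$. We normalize the triple index by
\[
\tau(\{y=0\},\{y=Ax\},\{x=0\})=\sign A .
\]
Given a path $\alpha(t)$, $0\le t\le1$, write $\Mas(\beta)=\Mas(V_1,V_\beta)$.

\begin{proposition}\label{P:jump}
Let $L$ be proper, and suppose that $\Delta_L$ does not vanish at the ends of the path. Then the increment of $\langle\widehat\Lambda^\alpha,\widehat\Gamma^\alpha\rangle$ along the path is $\pm\Mas(\beta)$, with a sign depending only on $n$.
\end{proposition}

\begin{proof}
The zero set of $\Delta_L$ is nowhere dense in the torus. After moving the path slightly and subdividing it, we may assume that it lies in one of the neighborhoods of Lemma \ref{L:normal}. Write $F_t$ and $A_t$ for the maps at $\alpha(t)$.

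The equation $h=0$ says that $y$ is orthogonal to the circle orbit through $x$. Thus the part of $\widehat H^\alpha$ with $x\neq0$ in our chart is an open subset of the tangent bundle of $(\C^{n-1}\setminus0)/S^1$. In it, $\widehat\Lambda^\alpha$ is the zero section and $\widehat\Gamma^\alpha$ is the graph of the vector field defined by $F_t$. Equivariant changes of coordinates have complex linear derivatives at the origin, so they preserve orientations, and $H^\alpha$ is co-oriented in $N^\alpha$ by $h$. Therefore, local intersection numbers agree with the indices of the vector field, up to a sign depending only on $n$.

Let $\chi$ be a cut-off function equal to $1$ near $0$ and vanishing on $[1,\infty)$. For a small $\delta>0$, modify $\widehat\Gamma^{\alpha(t)}$ by replacing $F_t$ with
\[
F_t(x)+\chi(|x|/\delta)\,(A_0-A_t)\,x.
\]
The new graph still lies in $\{h=0\}$, and its derivative at the origin is the invertible matrix $A_0$ for every $t$. Since $L$ is proper, its intersections with $\widehat\Lambda^{\alpha(t)}$ form a compact family. There is no modification at $t=0$. So the original intersection number at $t=0$ equals the modified one at $t=1$.

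It remains to compare the modified and the original fields at $t=1$. For small $\delta$, the original field has no zeros in $0<|x|\le\delta$. After rescaling by $\delta$, the modified field converges as $\delta\to0$ to $x\mapsto A(|x|)x$, where $A(r)$ is a path of Hermitian matrices from $A_0$ to $A_1$. Perturb this path so that its eigenvalues cross zero transversely and one at a time. Each crossing gives one orbit of zeros. The derivative of the field there is complex linear and invertible on the orthogonal complement of $\ker A(r)$, and its radial component has the sign of the crossing. That sign is therefore the index, and the sum of the indices is $\frac12(\sign A_1-\sign A_0)=\Mas(\beta)$.
\end{proof}

\subsection{Comparison with the signature}\label{S:sign}

\begin{proposition}\label{P:maslov}
Suppose that both ends of the path satisfy the hypothesis of Theorem \ref{T:CC}. Then, for every $\beta\in B_c$, the increment of $\sigma_{\widehat\beta}$ along the path is $2\epsilon\Mas(\beta)$.
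\end{proposition}

\begin{proof}
Acting by $\beta$ on one of the two disks of $\Sigma$ gives an isometry of $E$ which carries $(V_\beta,V_{\beta\gamma})$ to $(V_1,V_\gamma)$. Hence $\Mas(V_\beta,V_{\beta\gamma})=\Mas(\gamma)$. Choose, locally along the path, a Lagrangian transverse to $V_1$, $V_\beta$ and $V_{\beta\gamma}$. The cocycle identity for $\tau$ then gives
\[
2\Mas(\beta)+2\Mas(\gamma)-2\Mas(\beta\gamma)=\tau(V_1,V_\beta,V_{\beta\gamma})\,\Big|_{t=0}^{t=1}.
\]
By Theorem \ref{T:CC}, the difference between the increment of $\sigma_{\widehat\beta}$ and $2\epsilon\Mas(\beta)$ is a homomorphism $B_c\to\Z$.

The group $B_c$ is generated by half twists of two strands of the same color and full twists of two strands of different colors. The closure of such a generator has a C-complex with trivial first homology, so its signature vanishes identically. To compute $\Mas$, conjugate the generator so that it twists the first two strands. The linearized half twist is
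\[
(z_1,z_2)\mapsto((1-\omega_{c_1})z_1+\omega_{c_1}z_2,\;z_1),
\]
and the fixed space of either generator is $\{z_1=z_2\}$ for all $\alpha$. Thus $\dim V_1\cap V_\beta$ is constant and $\Mas(\beta)=0$. The homomorphism vanishes on generators, and so it is zero.
\end{proof}

Define $\varepsilon_n$ to be the product of $\epsilon$ and the sign in Proposition \ref{P:jump}. The two propositions prove Theorem \ref{T:wall} for those $\alpha$ that satisfy the hypothesis of Theorem \ref{T:CC}. Such $\alpha$ are dense, and both $h^\R_L$ and $\sigma_L$ are locally constant off the zero set of $\Delta_L$. This proves Theorem \ref{T:wall} in general.

\section{Parabolic representations of two-bridge knots}\label{S:riley}

\subsection{The setup}
Let $K$ be the two-bridge knot given by coprime odd integers $p>|q|$. Put $\epsilon_j=(-1)^{\lfloor jq/p\rfloor}$, so that $\epsilon_j=\epsilon_{p-j}$, and let $s=\epsilon_1+\ldots+\epsilon_{p-1}$. The Schubert diagram gives the presentation
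\[
\pi_1(S^3\setminus K)=\langle\, a,b\mid waw^{-1}=b\,\rangle,\qquad w=a^{\epsilon_1}b^{\epsilon_2}\cdots a^{\epsilon_{p-2}}b^{\epsilon_{p-1}}.
\]
The longitude paired with the meridian $a$ is $\ell=w^*w\,a^{-2s}$, where $w^*$ is obtained from $w$ by exchanging $a$ and $b$; see \cite{Riley1}. The signature is $\sigma(K)=-s$; see \cite[Section 9.3]{Murasugi}. In these conventions, $q=1$ gives a right-handed torus knot.

The bridge sphere has the group \eqref{E:sigma} with $n=2$. One of the two tangles imposes the relations $x_i=y_i$ and gives the curve $\widehat\Lambda^\alpha$ in the surface $\widehat H^\alpha$. The group of the other tangle is free on $a$ and $b$, and in it
\begin{equation}\label{E:bridge}
x_1=waw^{-1},\qquad y_1=b.
\end{equation}
It gives the curve $\widehat\Gamma^\alpha$. Each of the two curves is an open half-line; for instance, $\widehat\Gamma^\alpha$ is parameterized by $\tr(ab^{-1})\in(2,\infty)$.

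The trace is a submersion on $G\setminus\{\pm1\}$. Hence these manifolds, parameterized by the meridional trace, form smooth families over $0\le\alpha\le\pi/2$, including $\alpha=0$.

Every irreducible $\SL(2,\R)$ character of the knot group with meridional trace $2$ is the character of a representation with
\[
a=\begin{pmatrix}1&-u\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\u&1\end{pmatrix}
\]
for a unique $u>0$. Indeed, $a$ and $b$ are conjugate in the knot group, so after conjugating by a reflection if necessary they both lie in $C_0$. We use $u$ as the coordinate on $\widehat\Gamma^0$.

\subsection{The Euler number}
The lift $\widetilde a$ fixes $\Z$, and $\widetilde b$ fixes $\frac12+\Z$. Substitute these lifts into $w$ and define the continuous function
\[
\Theta(u)=2\,\widetilde w(0),\qquad u\geq0 .
\]

\begin{lemma}\label{L:theta}
The function $\Theta$ has the following properties.
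\begin{enumerate}
\item $\Theta(0)=0$, and $\Theta(u)\to s$ as $u\to\infty$.
\item A parameter $u>0$ gives a representation of the knot group if and only if $\Theta(u)$ is an odd integer. There are finitely many such $u$.
\item The Euler number of this representation is $\Theta(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $u\to\infty$, the map $\widetilde a^{\pm1}$ converges on each interval $(j,j+1)$, locally uniformly, to the constant map onto the right or the left endpoint according to the sign. The same holds for $\widetilde b^{\pm1}$ on the intervals $(j-\frac12,j+\frac12)$. Apply the letters of $w$ to $0$ from right to left. They alternate between $b$ and $a$, starting with $b$, so in the limit the letter with exponent $\epsilon_j$ moves the point by $\epsilon_j/2$.

(2) For $v\in\R^2$, let $T_v(z)=z-\det(v,z)\,v$. Then $a=T_{\sqrt u\,e_1}$ and $b=T_{\sqrt u\,e_2}$, so the relation $waw^{-1}=b$ holds if and only if $we_1=\pm e_2$. Transposition followed by conjugation by $\operatorname{diag}(1,-1)$ is an anti-automorphism exchanging $a$ and $b$. It fixes $w$ because $\epsilon_j=\epsilon_{p-j}$, and hence $w_{12}=-w_{21}$. Since $\det w=1$, the relation is equivalent to $w_{11}=0$, that is, to $\widetilde w(0)\in\frac12+\Z$. The entry $w_{11}$ is a polynomial in $u$ with constant term $1$, so it has finitely many roots.

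(3) Let $k=\Theta(u)$ be odd. Conjugation by the translation $t\mapsto t+k/2$ exchanges $\widetilde a$ and $\widetilde b$. Therefore
\[
\widetilde\ell(0)=\widetilde w^*(\widetilde w(0))=\widetilde w^*(k/2)=\widetilde w(0)+k/2=k. \qedhere
\]
\end{proof}

\subsection{The intersection signs}

\begin{lemma}\label{L:signs}
There is a co-orientation of $\widehat\Lambda^0$ in $\widehat H^0$ with the following property. Near any $u_0$ for which $k=\Theta(u_0)$ is odd, the side of $\widehat\Lambda^0$ containing the point $u\in\widehat\Gamma^0$ is given by the sign of $\Theta(u)-k$. Consequently, up to one overall sign, the local intersection number at each such $u_0$ is the local degree of $\Theta$.
\end{lemma}

\begin{proof}
At a point of $H^0$ near $\Lambda^0$, write $X_1=T_v$ and $Y_1=T_{v'}$, with the signs chosen so that $v$ is close to $v'$. The function $\psi=\det(v',v)$ is well defined, invariant under conjugation, and zero on $\Lambda^0$.

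We claim that $d\psi\neq0$ along $\widehat\Lambda^0$. Let $\xi$ be the trace-free part of $X_1X_2$. Conjugating $X_1$ and $X_2$ by $\exp(t\xi)$, while keeping $Y_1$ and $Y_2$ fixed, gives a path in $H^0$. The derivative of $\psi$ along it is $\det(v,X_1X_2v)$. If this were zero, $v$ would be a common eigenvector of $X_1$ and $X_2$, contrary to irreducibility.

Thus $\psi$ co-orients $\widehat\Lambda^0$. On $\widehat\Gamma^0$ we have $v=\pm\sqrt u\,we_1$ and $v'=\sqrt u\,e_2$ by \eqref{E:bridge}. The angle from $v'$ to $v$ is $\pi(\Theta(u)-k)/2$, which proves the first assertion. The second follows because the oriented curves $\widehat\Lambda^0$ and $\widehat\Gamma^0$ are connected.
\end{proof}

\subsection{Passing to rotations}
Denote by $\cZ$ the union of the spaces $\cZ^\alpha$ over $0<\alpha\le\pi/2$. For the application to surgeries, we need to separate the representations issuing from the Euler number $s-1$ from all the others.

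\begin{proposition}\label{P:top}
Suppose that $s>0$. There is an open and closed subset $\cZ'\subset\cZ$ whose fiber has intersection number $\pm1$ for all small $\alpha$, and on which $e\to s-1$ uniformly as $\alpha\to0$.
\end{proposition}

\begin{proof}
Let $\widehat\Lambda$, $\widehat\Gamma$ and $\widehat H$ be the total spaces of our families over $0\le\alpha\le\pi/2$. The first two are homeomorphic to $[0,\pi/2]\times(0,\infty)$. The hypersurface $\widehat\Lambda$ is closed in $\widehat H$, and the co-orientation of Lemma \ref{L:signs} extends over it. Collapsing the complement of a tubular neighborhood gives a map $\widehat H\to\R/2\Z$ which takes the value $1$ exactly on $\widehat\Lambda$ and increases across it. Its restriction to $\widehat\Gamma$ lifts to a function $\Theta':\widehat\Gamma\to\R$.

On $\widehat\Gamma^0$, the functions $\Theta$ and $\Theta'$ take odd values at the same finitely many points. By Lemma \ref{L:signs}, they approach and leave these values from the same sides. Between two consecutive such points, each function stays in one component of $\R\setminus(1+2\Z)$, so the two have the same increment. After adding an even constant to $\Theta'$, they agree at all these points. Put
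\[
\cZ'=\{\,\Theta'=s-1,\ \alpha>0\,\}.
\]
This set is open and closed in $\cZ$, on which $\Theta'$ takes only odd values.

The irreducible characters of the knot group are zeros of the Riley polynomial in $\tr a$ and $\tr(ab^{-1})$. Up to sign, it is monic in the second variable and equals $1$ at $(2,2)$; see \cite{Riley2}. Hence $\widehat\Lambda\cap\widehat\Gamma$ is compact over a small interval $[0,\alpha_0]$. Both assertions now follow from the corresponding ones at $\alpha=0$, which are given by Lemmas \ref{L:theta} and \ref{L:signs}.
\end{proof}

\section{Representations of surgeries}\label{S:order}

In this section $K$ is an alternating knot with a fixed bridge decomposition, $m$ is its meridian, and $\cZ$ is again the union of the $\cZ^\alpha$ over $0<\alpha\le\pi/2$.

\subsection{A criterion}

\begin{lemma}\label{L:flux}
Let $\cZ'\subset\cZ$ be open and closed. Suppose that its fiber has non-zero intersection number for all small $\alpha$, and that $\liminf e\geq e_0>0$ on $\cZ'$ as $\alpha\to0$. Then, for every non-zero rational $r<e_0$, there is a non-trivial homomorphism $\pi_1(S^3_r(K))\to\widetilde G$.
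\end{lemma}

\begin{proof}
Let $j=0$ if $r<0$, and $j=1$ if $r>0$. The function $\varphi(\alpha)=r\,(j-\alpha/\pi)$ is positive on $(0,\pi/2]$, and $\varphi(0)<e_0$.

We claim that $e(\rho)=\varphi(\alpha)$ at some point of $\cZ'$. If not, the set $\cZ'_+$ of points with $e>\varphi$ is open and closed in $\cZ$. It cannot accumulate at an abelian representation with $\alpha>0$, because $e=0$ there. By Proposition \ref{P:bound}, it is proper over $(0,\pi/2]$, so the intersection number of its fiber is constant. This fiber equals that of $\cZ'$ for small $\alpha$, and it is empty at $\alpha=\pi/2$. This contradiction proves the claim.

For such a $\rho$, multiply $\widetilde\rho$ by the central character sending $m$ to $\zeta^{-j}$. The translation numbers of $m$ and $\ell$ now satisfy $r\rot(m)+\rot(\ell)=0$. The peripheral subgroup maps to the centralizer of a lifted rotation, on which $\rot$ is an injective homomorphism. So the surgery slope maps to $1$. The resulting homomorphism is non-trivial because $\rho$ is irreducible.
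\end{proof}

\subsection{Positive knots}

\begin{lemma}\label{L:positive}
If $K$ has a positive alternating diagram, then $\liminf e\ge1$ on $\cZ$ as $\alpha\to0$.
\end{lemma}

\begin{proof}
Suppose that there is a sequence of irreducible representations with $\alpha\to0$ and $e\le1-2\delta$ for some $\delta>0$. Conjugate them so that $m$ maps to the standard rotation. Let $X_1,\ldots,X_N$ be the images of the Wirtinger generators.

The blackboard longitude $\ell m^N$ is the product of the generators of the arcs under which the knot passes. All the exponents are $+1$ because the diagram is positive, and each generator occurs once because it is alternating. With a suitable numbering, therefore,
\[
\widetilde X_1\cdots\widetilde X_N(t)=t+e+N\alpha/\pi\quad\text{for all } t\in\R.
\]
Each factor is increasing and moves every point to the right. It follows that, far enough along the sequence,
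\[
0\le\widetilde X_j(t)-t\le1-\delta\quad\text{for all $j$ and $t$.}
\]
By the Cartan decomposition, the oscillation of $\widetilde g(t)-t$ tends to $1$ as $g\to\infty$ in $G$. So the matrices $X_j$ are bounded, and a subsequence of the representations converges. The limit kills $m$, hence it is trivial, and all $X_j\to1$.

Let $D=\max\|X_i-X_j\|$. The Wirtinger relation $X_k=X_jX_iX_j^{-1}$ can be written as
\[
X_k-X_i=\big((X_j-1)(X_i-X_j)-(X_i-X_j)(X_j-1)\big)\,X_j^{-1},
\]
so consecutive arcs satisfy $\|X_k-X_i\|\le o(1)\,D$. Summing along the knot gives $D\le o(1)\,D$. Thus $D=0$ eventually, which contradicts irreducibility.
\end{proof}

\section{Proof of Theorems \ref{T:main}, \ref{T:riley} and \ref{T:order}}

\begin{proof}[Proof of Theorem \ref{T:main}]
The link $L$ has a connected alternating diagram, so it is proper by Proposition \ref{P:bound}. Compactness then follows as in Section \ref{S:def}. A non-split alternating link has non-zero determinant, hence $\Delta_L(-1,\ldots,-1)\ne0$. Proposition \ref{P:bound} gives $h^\R_L(\pi/2,\ldots,\pi/2)=0$, and \eqref{E:main} follows from Theorem \ref{T:wall}.
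\end{proof}

\begin{example}
For the $(2,2n)$-torus link with $n>0$, a representation is irreducible exactly when the centers of $X_1$ and $X_2$ are distinct, and the relation then reads $\tr(X_1X_2)=2\cos(\pi j/n)$ with $0<j<n$. By \eqref{E:cos}, there is one conjugacy class for each $j$ with $\cos(\pi j/n)<\cos(\alpha_1+\alpha_2)$. If $k\pi/n<\alpha_1+\alpha_2<(k+1)\pi/n$ with $k<n$, this gives $n-1-k$ classes. The values $\sigma_L(\omega)=n-2k-1$ and $\sigma_L(-1,-1)=1-n$, computed from \cite[Section 6]{LS}, agree with \eqref{E:main}.
\end{example}

\begin{proof}[Proof of Theorem \ref{T:riley}]
The multiplicities in $\widetilde h(K)$ are the local intersection numbers of $\widehat\Lambda^0$ and $\widehat\Gamma^0$ in the character variety of the bridge sphere. By Lemma \ref{L:theta}, all Euler numbers are odd. For odd $k$, the sum of the local degrees of $\Theta$ over $\Theta^{-1}(k)$ is $\sign(s)$ if $k$ lies between $0$ and $s$, and is zero otherwise. Lemma \ref{L:signs} now gives
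\[
\widetilde h(K)=\pm\sign(s)\sum_{0<k<|s|,\ k\text{ odd}}(t^k+t^{-k})=\pm\,\frac{t^s-t^{-s}}{t-t^{-1}}.
\]
With the orientations of \cite{DR}, the total count of parabolic characters of a two-bridge knot is $-\sigma(K)/2=s/2$. So the sign is $+$ whenever $s\neq0$. The last assertion follows from Lemma \ref{L:theta} and the intermediate value theorem, since conjugation by a reflection negates the Euler number.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:order}]
By \cite[Theorem 1.1]{BRW}, a closed orientable irreducible $3$-manifold has a left-orderable fundamental group as soon as that group has a non-trivial homomorphism to a left-orderable group.

The only reducible surgeries on non-trivial alternating knots are the $2n$-surgeries on the $(2,n)$-torus knots \cite{MT}, and these lie outside the ranges in (1) and (2). For $r=0$, use the homomorphism onto $\Z$. For $r\neq0$, part (1) follows from Proposition \ref{P:top} and Lemma \ref{L:flux}, with $e_0=s-1=|\sigma(K)|-1$.

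In part (2), the knot is special alternating, so $\sigma(K)=-2g(K)\neq0$ by \cite{Murasugi65}. For small $\alpha$ we have $\Delta_K(\omega)\ne0$ and $\sigma_K(\omega)=0$, and Theorem \ref{T:main} gives $h^\R_K(\alpha)=g(K)$. By Lemma \ref{L:positive}, we may apply Lemma \ref{L:flux} with $\cZ'=\cZ$ and $e_0=1$.

For part (3), let $Y$ be the cover, and let $\Pi$ be the kernel of the map from the link group to the deck group. Then $\Pi$ contains the commutator subgroup, and $\pi_1(Y)$ is the quotient of $\Pi$ by those powers of meridians that lie in $\Pi$. Since $L$ is prime and non-split, $Y$ is irreducible by the equivariant sphere theorem; see \cite[Chapter 3]{BMP}.

If $\Delta_L(\omega)=0$, then \eqref{E:alex} gives a non-abelian action of the link group on $\C$ in which the meridians are rotations with linear parts $\omega_j$. The group $\Pi$ acts by translations, and a power of a meridian lying in $\Pi$ acts trivially. We obtain a non-trivial homomorphism from $\pi_1(Y)$ to the left-orderable group $\C$.

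If $\Delta_L(\omega)\neq0$, Theorem \ref{T:main} gives an irreducible representation $\rho$ with meridians in the classes $C_{\alpha_j}$. Let $\nu$ be the homomorphism from the link group to $\R$ which sends the meridians of $L_j$ to $\alpha_j/\pi$. It takes integer values on $\Pi$, so $\gamma\mapsto\widetilde\rho(\gamma)\,\zeta^{-\nu(\gamma)}$ is a homomorphism $\Pi\to\widetilde G$. It kills every power of a meridian that lies in $\Pi$, and it agrees with $\widetilde\rho$ on the commutator subgroup. It therefore induces a non-trivial homomorphism $\pi_1(Y)\to\widetilde G$.
\end{proof}

\begin{remark}
Let $L$ be an alternating two-component link with non-zero linking number. Combining \eqref{E:main} with the formula of Liu and Saveliev \cite{LS} gives
\[
h_L(\alpha_1,\alpha_2)+h^\R_L(\alpha_1,\alpha_2)+h^\R_L(\alpha_1,\pi-\alpha_2)=-\sigma_L(-1,-1)
\]
whenever $\Delta_L(\omega_1,\omega_2^{\pm1})\ne0$. After changing the sign of the second meridian in the last term, the left side counts all irreducible real characters with meridional traces $2\cos\alpha_1$ and $2\cos\alpha_2$. This total does not depend on the traces, so the conservation law of \cite{DR} for small knots also holds for these links.
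\end{remark}

\begin{thebibliography}{99}

\bibitem{BC} L.~B\'enard, A.~Conway, \emph{A multivariable Casson--Lin type invariant}, Ann. Inst. Fourier (Grenoble) \textbf{70} (2020), 1029--1084

\bibitem{BBG} M.~Boileau, S.~Boyer, C.~Gordon, \emph{Branched covers of quasi-positive links and L-spaces}, J. Topol. \textbf{12} (2019), 536--576

\bibitem{BMP} M.~Boileau, S.~Maillot, J.~Porti, Three-Dimensional Orbifolds and Their Geometric Structures. Panoramas et Synth\`eses 15, Soc. Math. France, 2003

\bibitem{BGW} S.~Boyer, C.~Gordon, L.~Watson, \emph{On L-spaces and left-orderable fundamental groups}, Math. Ann. \textbf{356} (2013), 1213--1245

\bibitem{BRW} S.~Boyer, D.~Rolfsen, B.~Wiest, \emph{Orderable 3-manifold groups}, Ann. Inst. Fourier (Grenoble) \textbf{55} (2005), 243--288

\bibitem{CLM} S.~Cappell, R.~Lee, E.~Miller, \emph{On the Maslov index}, Comm. Pure Appl. Math. \textbf{47} (1994), 121--186

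\bibitem{CC} D.~Cimasoni, A.~Conway, \emph{Coloured tangles and signatures}, Math. Proc. Cambridge Philos. Soc. \textbf{164} (2018), 493--530

\bibitem{CF} D.~Cimasoni, V.~Florens, \emph{Generalized Seifert surfaces and signatures of colored links}, Trans. Amer. Math. Soc. \textbf{360} (2008), 1223--1264

\bibitem{CD} M.~Culler, N.~Dunfield, \emph{Orderability and Dehn filling}, Geom. Topol. \textbf{22} (2018), 1405--1457

\bibitem{CS} M.~Culler, P.~Shalen, \emph{Varieties of group representations and splittings of 3-manifolds}, Ann. of Math. \textbf{117} (1983), 109--146

\bibitem{DR} N.~Dunfield, J.~Rasmussen, \emph{A unified Casson--Lin invariant for the real forms of $\SL(2)$}. arXiv:2209.03382

\bibitem{GG} J.-M.~Gambaudo, \'E.~Ghys, \emph{Braids and signatures}, Bull. Soc. Math. France \textbf{133} (2005), 541--579

\bibitem{Gao} X.~Gao, \emph{Slope of orderable Dehn filling of two-bridge knots}, J. Knot Theory Ramifications \textbf{31} (2022)

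\bibitem{Gordon} C.~Gordon, \emph{Riley's conjecture on $\SL(2,\R)$ representations of 2-bridge knots}, J. Knot Theory Ramifications \textbf{26} (2017), 1740003

\bibitem{Greene} J.~Greene, \emph{Alternating links and left-orderability}, Proc. Amer. Math. Soc. \textbf{146} (2018), 2707--2709

\bibitem{Herald} C.~Herald, \emph{Flat connections, the Alexander invariant, and Casson's invariant}, Comm. Anal. Geom. \textbf{5} (1997), 93--120

\bibitem{HK} M.~Heusener, J.~Kroll, \emph{Deforming abelian $\SU(2)$-representations of knot groups}, Comment. Math. Helv. \textbf{73} (1998), 480--498

\bibitem{Hu} Y.~Hu, \emph{Left-orderability and cyclic branched coverings}, Algebr. Geom. Topol. \textbf{15} (2015), 399--413

\bibitem{KTT} V.~T.~Khoi, M.~Teragaito, A.~Tran, \emph{Left orderable surgeries of double twist knots II}, Canad. Math. Bull. \textbf{64} (2021), 624--637

\bibitem{Lin} X.-S.~Lin, \emph{A knot invariant via representation spaces}, J. Differential Geom. \textbf{35} (1992), 337--357

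\bibitem{LS} Z.~Liu, N.~Saveliev, \emph{The B\'enard--Conway invariant of two-component links}, Pacific J. Math. \textbf{341} (2026), 379--401

\bibitem{MT} W.~Menasco, M.~Thistlethwaite, \emph{Surfaces with boundary in alternating knot exteriors}, J. Reine Angew. Math. \textbf{426} (1992), 47--65

\bibitem{Murasugi65} K.~Murasugi, \emph{On a certain numerical invariant of link types}, Trans. Amer. Math. Soc. \textbf{117} (1965), 387--422

\bibitem{Murasugi} K.~Murasugi, Knot Theory and Its Applications. Birkh\"auser, 1996

\bibitem{Oertel} U.~Oertel, \emph{Closed incompressible surfaces in complements of star links}, Pacific J. Math. \textbf{111} (1984), 209--230

\bibitem{Riley1} R.~Riley, \emph{Parabolic representations of knot groups, I}, Proc. London Math. Soc. \textbf{24} (1972), 217--242

\bibitem{Riley2} R.~Riley, \emph{Nonabelian representations of 2-bridge knot groups}, Quart. J. Math. Oxford \textbf{35} (1984), 191--208

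\bibitem{RS} J.~Robbin, D.~Salamon, \emph{The Maslov index for paths}, Topology \textbf{32} (1993), 827--844

\bibitem{Wang} Y.~Wang, \emph{Real ideal points, Conway spheres, and left-orderable Dehn fillings}. Preprint arXiv:2608.26564

\end{thebibliography}

\end{document}
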